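# Spin(7)-manifolds via twisted connected sums and real semi-Fano 3-folds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the twisted connected sum construction from $G_2$-manifolds to compact 8-manifolds with holonomy $\mathrm{Spin}(7)$. One half of the sum is a free quotient of $T^2\times V$, where $V$ is an asymptotically cylindrical Calabi–Yau 3-fold with a real structure. The other half is an asymptotically cylindrical Calabi–Yau 4-fold, and the two are joined by a hyper-Kähler rotation. The main results are:

1. Every building block with a real structure whose K3 surface has a real point yields compact manifolds with holonomy exactly $\mathrm{Spin}(7)$. In particular, every toric semi-Fano 3-fold does.
2. We compute the Betti numbers of these manifolds. Four families of Fano 3-folds already give 1024 different sets of Betti numbers.
3. The Euler characteristic of a compact manifold with holonomy $\mathrm{Spin}(7)$ can be zero or negative, and so can its signature.

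## 1. Introduction

This paper gives a new construction of closed Riemannian 8-manifolds with holonomy group $\mathrm{Spin}(7)$. Its model is the *twisted connected sum* of Kovalev [Ko1], which goes back to a suggestion of Donaldson. There one glues $S^1\times V_+$ to $S^1\times V_-$, where $V_\pm$ are asymptotically cylindrical (ACyl) Calabi–Yau 3-folds. The two complex structures differ on the asymptotic K3 surface by a hyper-Kähler rotation, so the sum has larger holonomy than either half. Corti, Haskins, Nordström and Pacini [CHNP1, CHNP2] developed this into a way of obtaining $G_2$-manifolds in very large numbers, with computable topology, from semi-Fano 3-folds.

*Known constructions in dimension eight.* Far fewer compact manifolds with holonomy $\mathrm{Spin}(7)$ are known, and as far as we are aware all have been obtained by desingularising $\mathrm{Spin}(7)$-orbifolds. Joyce's resolutions of flat orbifolds realise 181 sets of Betti numbers [J1, J3]. His second construction [J2], from Calabi–Yau 4-orbifolds with antiholomorphic involution, adds a short list, which Clancy [Cl] extended. Kovalev [Ko2] and Doi–Yotsutani [DY] combined that construction with cylindrical ends, but there too the full holonomy comes from resolving orbifold points. More recently Majewski [Ma] has given a resolution theorem for non-flat orbifolds, and Bazaikin [Ba] a non-formal example.

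The closest approach to a twisted connected sum is due to Braun and Schäfer-Nameki [BS]. Guided by one of Joyce's examples and by string dualities, they proposed gluing an ACyl Calabi–Yau 4-fold to the product of a circle and an ACyl $G_2$-manifold. The difficulty is to find halves whose ends agree, since there is no Calabi–Yau theorem for $G_2$-manifolds. This leaves the following problem.

**Question.** Is there a twisted connected sum construction of compact manifolds with holonomy $\mathrm{Spin}(7)$ whose only input is algebraic geometry of the kind used in [CHNP2]?

We show that there is.

*Real structures and hyper-Kähler rotations.* Gluing $T^2\times V_+$ to $T^2\times V_-$ always leaves an infinite fundamental group. Instead we take a single ACyl Calabi–Yau 3-fold $V=Z\setminus S$ with an antiholomorphic involution $\tau$. We divide $T^2\times V$ by the product of $\tau$ with a glide reflection of $T^2$. The quotient $M_+$ is smooth and has a torsion-free $\mathrm{Spin}(7)$-structure, although its complex structure is defined only up to sign.

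After a hyper-Kähler rotation, the real structure of the K3 surface $S$ becomes a holomorphic involution and its real locus becomes a complex curve. So the *end* of $M_+$ is a Calabi–Yau cylinder for a different complex structure. We show that if the real locus is non-empty, then this cylinder is always the end of a simply-connected Calabi–Yau 4-fold, in four ways.

**Main Theorem.** *Let $(Z,S,\tau)$ be a real building block (Definition 3.1). Suppose that the real locus of $S$ is non-empty, with $k$ components whose genera add up to $g$. Then for each $n\in\{1,2,3,4\}$ the twisted connected sum $M_n(Z,\tau)$ is a closed simply-connected 8-manifold that admits metrics with holonomy exactly $\mathrm{Spin}(7)$. Its Euler characteristic and signature are*
$$\chi=144+6n(k-g),\qquad \sigma=64+2n(k-g).$$

*The topology of the new manifolds.* Theorem 4.3 gives all the Betti numbers of $M_n(Z,\tau)$. In Section 6 we deduce the following.

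- Four families of Fano 3-folds of Picard rank one give 1024 different triples $(b^2,b^3,b^4)$, about five times as many as Joyce's two constructions together.
- There are examples with $\chi=0$. They have holonomy $\mathrm{Spin}(7)$ and carry a nowhere-vanishing vector field.
- There are examples with $(\chi,\sigma)=(-48,0)$ and $(-72,-8)$.

We know of no earlier example with $\chi\le 0$.

*Sources of the ideas.* The building blocks, the twisted gluing and the use of the Torelli theorem to control two complex structures at once come from [Ko1, CHNP2]. Dividing by a free involution before gluing is the idea behind the extra-twisted connected sums of [No]. Our 4-folds are ACyl versions of those of Borcea and Voisin [Bo, Vo], whose Euler characteristics can also be negative, and they are analogous to the 3-folds of Kovalev–Lee [KL]. Turning a real structure into a holomorphic involution by rotation is a standard device in real algebraic geometry [DIK]. The analytic input consists of theorems of Haskins–Hein–Nordström [HHN] and Joyce [J3]; the latter was applied to long necks in [Ko2, DY].

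Omitting one blow-up in our construction would give an orbifold with singularities of codimension four, as studied in [Ma]. We do not use that theory, because the blow-up takes place inside the Kähler half before any metric is chosen.

*Structure of paper.* Section 2 fixes conventions and states the results we quote. Section 3 builds the two halves and glues them. Section 4 computes the topology of the sum and deduces its holonomy. Section 5 finds real K3 surfaces with prescribed real locus and polarisation, and Section 6 uses them to give examples. Section 7 contains some closing remarks.

## 2. Preliminaries: Spin(7) and SU(m) geometry

### Spin(7)-structures and Calabi–Yau structures

Let $\omega_0=\frac i2\sum dz_j\wedge d\bar z_j$ and $\Omega_0=dz_1\wedge\dots\wedge dz_m$ on $\mathbb C^m$. A *Calabi–Yau structure* on a $2m$-manifold is a pair of closed forms $(\omega,\Omega)$ pointwise equivalent to $(\omega_0,\Omega_0)$.

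A *$\mathrm{Spin}(7)$-structure* on an 8-manifold is a 4-form $\Phi$ pointwise equivalent to $\frac12\omega_0^2+\operatorname{Re}\Omega_0$ on $\mathbb C^4$. It determines a metric and an orientation. It is *torsion-free* if $d\Phi=0$, and then the holonomy is contained in $\mathrm{Spin}(7)$. A Calabi–Yau 4-fold therefore has the torsion-free $\mathrm{Spin}(7)$-structure
$$\Phi=\tfrac12\omega^2+\operatorname{Re}\Omega, \tag{2.1}$$
which induces the Kähler metric and the complex orientation. This form is unchanged if $(\omega,\Omega)$ is replaced by $(-\omega,\bar\Omega)$.

On a 4-manifold we write a Calabi–Yau structure as $(\omega^I,\omega^J+i\omega^K)$, and denote its complex structure by $I$. Its *hyper-Kähler rotation* $(\omega^J,\omega^I-i\omega^K)$ is another Calabi–Yau structure with the same metric. We denote the rotated complex structure by $J$.

**Lemma 2.2.** *On a product of two Calabi–Yau surfaces, the form (2.1) is unchanged if both factors are hyper-Kähler rotated.*

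*Proof.* Let the factors be $(\eta^I,\eta^J+i\eta^K)$ and $(\omega^I,\omega^J+i\omega^K)$. Then
$$\Phi=\tfrac12(\eta^I)^2+\tfrac12(\omega^I)^2+\eta^I\wedge\omega^I+\eta^J\wedge\omega^J-\eta^K\wedge\omega^K .$$
The first two terms are the volume forms of the factors. The rotation exchanges the next two terms and fixes the last. ∎

We need two theorems of Joyce.

**Theorem 2.3** ([J3, Theorem 13.6.1]). *Given $\lambda,\mu,\nu>0$ there are $s_0,K>0$ such that the following holds for $0<s\le s_0$. Let $\Phi$ be a $\mathrm{Spin}(7)$-structure on a closed 8-manifold, and $\phi$ a smooth 4-form with $d\Phi+d\phi=0$. Suppose that*

1. *$\|\phi\|_{L^2}\le\lambda s^{13/3}$ and $\|d\phi\|_{L^{10}}\le\lambda s^{7/5}$;*
2. *the injectivity radius is at least $\mu s$;*
3. *the Riemann curvature is bounded by $\nu s^{-2}$.*

*Then there is a torsion-free $\mathrm{Spin}(7)$-structure $\tilde\Phi$ with $\|\tilde\Phi-\Phi\|_{C^0}\le Ks^{1/3}$.*

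**Theorem 2.4** ([J3, Theorem 10.6.1]). *A closed 8-manifold $M$ with a torsion-free $\mathrm{Spin}(7)$-structure satisfies*
$$24\hat A(M)=-1+b^1-b^2+b^3+b^4_+-2b^4_-,$$
*or equivalently $48\hat A=3\sigma-\chi$. If $M$ is simply-connected, then the holonomy is exactly $\mathrm{Spin}(7)$ if and only if $\hat A(M)=1$.*

### Asymptotically cylindrical Calabi–Yau manifolds

Let $\bar W$ be a compact Kähler orbifold of complex dimension at least 2, and $\bar D$ an anticanonical orbifold divisor whose complement $W$ is smooth. Assume that a neighbourhood of $\bar D$ has the form $\mathcal D/G$, where:

- $\zeta\colon\mathcal D\to\Delta$ is a proper holomorphic submersion onto a disc, with connected central fibre $D$, and $\bar D=D/G$;
- $G$ is either trivial, or generated by an involution that sends $\zeta$ to $-\zeta$ and acts non-trivially on $D$.

Fix a smooth $G$-equivariant trivialisation $\mathcal D\cong\Delta\times D$ of $\zeta$ that is the identity on $D$. Writing $\zeta=e^{-t-i\vartheta}$ identifies the end of $W$ with that of $(\mathbb R^+\times S^1\times D)/G$. Throughout, $S^1=\mathbb R/2\pi\mathbb Z$.

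**Theorem 2.5** ([HHN, Theorems D and E, Remark 1.7]). *Let $\mathfrak k$ be a Kähler class on $\bar W$, and $(\omega_D,\Omega_D)$ a Calabi–Yau structure on $D$ with $[\omega_D]=\mathfrak k|_D$. Let $\Omega$ be the meromorphic volume form on $\bar W$ with a simple pole along $\bar D$ and leading term $-\zeta^{-1}d\zeta\wedge\Omega_D$. Then there is a unique $\omega\in\mathfrak k|_W$ such that $(\omega,\Omega)$ is a Calabi–Yau structure converging exponentially, with all derivatives, to*
$$\omega_\infty=dt\wedge d\vartheta+\omega_D,\qquad \Omega_\infty=(dt+i\,d\vartheta)\wedge\Omega_D .$$

*Remark.* In [HHN] the end is parametrised by a particular exponential map on the normal bundle of $\bar D$. The transition to our trivialisation is a smooth map $(\zeta,p)\mapsto(c\zeta+O(|\zeta|^2),\,p+O(|\zeta|))$ with $c$ constant. On the cylinder this differs from a translation by $O(e^{-t})$, with all derivatives. So the statement holds for any trivialisation as above.

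## 3. The twisted connected sum construction of Spin(7)-manifolds

### Real building blocks

We need only part of the definition of a building block in [CHNP2, §3].

**Definition 3.1.** A *building block* is a smooth projective 3-fold $Z$ with a morphism $f\colon Z\to\mathbb P^1$ such that the fibre $S=f^*(\infty)$ is a smooth anticanonical K3 surface and $V=Z\setminus S$ is simply-connected. It is *real* if it is equipped with an antiholomorphic involution $\tau$ with $f\circ\tau=\bar f$. We write $\iota=\tau|_S$, and call the fixed set $C$ of $\iota$ the *real locus* of $S$.

A smooth projective 3-fold $Y$ is *weak Fano* if $-K_Y$ is nef and big. It is *semi-Fano* if in addition its anticanonical morphism contracts no divisor to a point.

**Proposition 3.2.** *Let $Y$ be a weak Fano 3-fold with $|-K_Y|$ base-point free, and let $\tau$ be an antiholomorphic involution of $Y$.*

1. *For every smooth $\tau$-invariant $S\in|-K_Y|$ there is a smooth curve $B\subset S$ such that the blow-up $Z$ of $Y$ along $B$ is a real building block with K3 surface $S$.*
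2. *If $\tau$ has a fixed point, then there is such an $S$ with non-empty real locus.*

*Proof.* (1) The involution acts antilinearly on $H^0(-K_Y)$, so the real sections are Zariski dense. The K3 surface $S$ is defined by a real section $s$. By Bertini's theorem a general real section $s'$ cuts out a smooth curve $B$ on $S$. On the blow-up, $f=s'/s$ is a morphism with anticanonical fibres, and $f\circ\tau=\bar f$.

Weak Fano 3-folds are simply-connected, so $\pi_1(V)$ is normally generated by a meridian of $S$. An exceptional line of the blow-up meets $S$ once transversally, so the meridian is trivial.

(2) By Bertini's theorem some smooth invariant $S$ exists. Form the pencil as in (1). The fixed set of $\tau$ is a totally real 3-manifold, so it lies in no proper subvariety. It therefore has a point outside $B$ and outside the finitely many singular members of the pencil. The member through that point is smooth and invariant. ∎

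**Lemma 3.3.** *Let $(Z,S,\tau)$ be a real building block. Then $S$ has a Calabi–Yau structure $(\omega^I,\omega^J+i\omega^K)$ with*
$$\iota^*\omega^I=-\omega^I,\qquad \iota^*\omega^J=\omega^J,\qquad \iota^*\omega^K=-\omega^K .$$
*Moreover, $V$ has a Calabi–Yau structure $(\omega_V,\Omega_V)$ with $\tau^*\omega_V=-\omega_V$ and $\tau^*\Omega_V=\bar\Omega_V$. It converges exponentially to*
$$\big(dt\wedge d\vartheta+\omega^I,\ (dt+i\,d\vartheta)\wedge(\omega^J+i\omega^K)\big)$$
*in coordinates in which $\tau(t,\vartheta,p)=(t,-\vartheta,\iota p)$.*

*Proof.* If $\mathfrak k_0$ is a Kähler class on $Z$, then so is $\mathfrak k=\mathfrak k_0-\tau^*\mathfrak k_0$. Let $\omega^I$ be the Ricci-flat Kähler form in $\mathfrak k|_S$. By uniqueness, $-\iota^*\omega^I=\omega^I$. For a normalised holomorphic 2-form $\Omega_S$, the form $\iota^*\bar\Omega_S$ is a unit multiple of $\Omega_S$. After changing the phase of $\Omega_S$ the two are equal. Writing $\Omega_S=\omega^J+i\omega^K$ proves the first claim.

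Put $\zeta=1/f$. Trivialise $\zeta$ near $S$ by radial parallel transport with respect to a $\tau$-invariant metric. Then $\tau(\zeta,p)=(\bar\zeta,\iota p)$. Let $(\omega_V,\Omega_V)$ be given by Theorem 2.5. The pair $(-\tau^*\omega_V,\tau^*\bar\Omega_V)$ satisfies the same conditions, so the two pairs coincide. ∎

In particular, $\iota$ is a holomorphic involution of the rotated K3 surface $(S,J)$, and it changes the sign of the holomorphic form $\omega^I-i\omega^K$. Hence $C$ is a smooth complex curve in $(S,J)$.

The first half of the sum is
$$M_+=(T^2\times V)/\gamma,\qquad \gamma(x,y,q)=(x+\pi,-y,\tau q), \tag{3.4}$$
where $T^2=S^1\times S^1$. The involution $\gamma$ is free. It sends the Calabi–Yau structure
$$\omega=dx\wedge dy+\omega_V,\qquad \Omega=\Omega_V\wedge(dx+i\,dy)$$
to $(-\omega,\bar\Omega)$. So (2.1) descends to a torsion-free $\mathrm{Spin}(7)$-structure $\Phi_+$ on $M_+$. The cross-section of the end is
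$$N=(T^3\times S)\,\big/\,\big((x,y,\vartheta,p)\sim(x+\pi,-y,-\vartheta,\iota p)\big).$$

### ACyl Calabi–Yau 4-folds from rational elliptic surfaces

Let $E=\mathbb C/2\pi(\mathbb Z+i\mathbb Z)$, with coordinate $w$.

**Lemma 3.5.** *For each $n\in\{1,2,3,4\}$ there is a rational elliptic surface $z\colon\bar X\to\mathbb P^1$ with a section, and an involution $j$ of $\bar X$ covering $z\mapsto-z$, such that:*

1. *the fibre over $\infty$ is $E$, and $j$ acts on it by $w\mapsto-w$;*
2. *$j$ changes the sign of the 2-form $\Omega_X$ that has a simple pole along $E$ and no zeros;*
3. *the fixed set $\Gamma$ of $j$ in $X=\bar X\setminus E$ consists of $n$ disjoint smooth rational curves.*

*Proof.* Put
$$G_n(u,s)=(u+s)(u+2s)(u+3s)+q_n(u,s),$$
where
$$q_1=u^2+s,\qquad q_2=u^2+s^2,\qquad q_3=u^2,\qquad q_4=(u+s)^2 .$$
In each case $G_n(u,0)=u^2(u+1)$. For small $s$, the critical value of $G_n(\cdot,s)$ near $u=0$ has leading term $s$, $s^2$, $6s^3$ and $-s^4$ respectively. So the discriminant of $G_n(\cdot,s)$ vanishes to order exactly $n$ at $s=0$.

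The Weierstrass equation $v^2=G_n(u,z^2)$ has coefficients of degrees at most $2,4,6$ in $z$. Its discriminant has degree 12 and a zero of order $2n$ at $z=0$, where the fibre is nodal. The equation is therefore minimal. Its minimal resolution $\bar X$ is a rational elliptic surface with a fibre of type $I_{2n}$ over $0$. Let $j$ be the lift of $(u,v,z)\mapsto(u,v,-z)$. Then (2) holds, since $\Omega_X=dz\wedge du/v$.

Near $z=\infty$ use the coordinates $\zeta=1/z$, $u'=\zeta^2u$, $v'=\zeta^3v$. The fibre over $\infty$ is $v'^2=(u'+1)(u'+2)(u'+3)$. The three roots are equally spaced, so this curve is isomorphic to $E$. The involution acts on it by $v'\mapsto-v'$, which proves (1).

By (2), the eigenvalues of $j$ at a fixed point in $X$ are $1$ and $-1$. So $\Gamma$ is a smooth curve in the fibre over $0$, which is a cycle of $2n$ rational curves. The involution fixes the identity component of this cycle pointwise, so it preserves every component and every node. Exactly one of the two components through each node lies in $\Gamma$. Thus $\Gamma$ consists of every second component, which proves (3). ∎

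From now on assume that $C\ne\emptyset$. Let $\bar P$ be the blow-up of $\bar X\times(S,J)$ along $\Gamma\times C$, and let $P\subset\bar P$ be the complement of $E\times S$. The involution $j\times\iota$ acts as $-1$ on the normal bundle of $\Gamma\times C$. So its fixed set in $P$ is the exceptional divisor, and
$$M_-=P/(j\times\iota)$$
is a smooth complex 4-fold. This is the second half of the sum.

**Proposition 3.6.** *The end of $M_-$ is the quotient of $\mathbb R^+\times S^1\times E\times S$ by $(t',x',w,p)\mapsto(t',x'+\pi,-w,\iota p)$. There is a Calabi–Yau structure on $M_-$ that converges exponentially to*
$$\big(dt'\wedge dx'+\tfrac i2dw\wedge d\bar w+\omega^J,\ \ i(dt'+i\,dx')\wedge dw\wedge(\omega^I-i\omega^K)\big).$$

*Proof.* We apply Theorem 2.5 to $\bar W=\bar P/(j\times\iota)$, with $D=E\times S$, $G=\mathbb Z/2$ and $\zeta=1/z=e^{-t'-ix'}$. We regard $\bar W$ as smooth along the image of the exceptional divisor, so all its orbifold points lie in $\bar D$.

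The form $\Omega_X\wedge(\omega^I-i\omega^K)$ is invariant, because both factors change sign. Its pull-back to $\bar P$ has a simple pole along $D$. It vanishes only on the exceptional divisor, to first order, and that is the ramification divisor of the quotient map. So the form descends to one with no zeros, and $\bar D$ is anticanonical.

Choose a $j$-invariant Kähler class $\kappa$ on $\bar X$ with $\kappa\cdot E=4\pi^2$. Subtracting a small multiple of the exceptional divisor from $\kappa+[\omega^J]$ gives an invariant Kähler class on $\bar P$. An invariant Kähler form in this class descends to $\bar W$, with continuous strictly plurisubharmonic local potentials along the branch divisor. Richberg's smoothing (see [Va]), carried out near that divisor, turns it into an orbifold Kähler form. Its class restricts on $D$ to that of $\omega_D=\frac i2dw\wedge d\bar w+\omega^J$. Now take $\Omega_D=i\,dw\wedge(\omega^I-i\omega^K)$. ∎

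Let $\Phi_-$ be the form (2.1) of this Calabi–Yau structure.

### The gluing procedure

For large $T$, truncate $M_+$ at $t=T+1$ and $M_-$ at $t'=T+1$. Identify the collars $T<t<T+1$ and $T<t'<T+1$ by
$$F(t,x,y,\vartheta,p)=(t',x',w,p)=(2T+1-t,\,-x,\,y+i\vartheta,\,p). \tag{3.7}$$
This map intertwines the two involutions, so it is defined on the quotients. The result is a closed 8-manifold whose diffeomorphism type does not depend on $T$. We call it the *twisted connected sum* $M=M_n(Z,\tau)$.

**Lemma 3.8.** *The map $F$ identifies the asymptotic limits of $\Phi_+$ and $\Phi_-$.*

*Proof.* On $\mathbb R\times T^3$ put
$$\eta^I=dt\wedge d\vartheta+dx\wedge dy,\qquad \eta^J=dt\wedge dx+dy\wedge d\vartheta,\qquad \eta^K=dt\wedge dy+d\vartheta\wedge dx .$$
Then
$$\eta^J+i\eta^K=(dt+i\,d\vartheta)\wedge(dx+i\,dy),\qquad \eta^I-i\eta^K=-i(dt+i\,dx)\wedge(dy+i\,d\vartheta).$$
The limit of the Calabi–Yau structure on $T^2\times V$ is therefore
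$$\big(\eta^I+\omega^I,\ (\eta^J+i\eta^K)\wedge(\omega^J+i\omega^K)\big).$$
The limit in Proposition 3.6 pulls back under $F$ to
$$\big(\eta^J+\omega^J,\ (\eta^I-i\eta^K)\wedge(\omega^I-i\omega^K)\big).$$
By Lemma 2.2 these define the same 4-form. ∎

**Theorem 3.9.** *The manifold $M_n(Z,\tau)$ admits torsion-free $\mathrm{Spin}(7)$-structures.*

*Proof.* Let $\Phi_\infty$ be the common limit, and write $t$ for the cylindrical coordinate on either half. On each end, $\Phi_\pm-\Phi_\infty$ is closed and is $O(e^{-\delta t})$ with all derivatives, for some $\delta>0$. It equals $d\alpha_\pm$, where
$$\alpha_\pm=-\int_t^\infty\partial_t\lrcorner(\Phi_\pm-\Phi_\infty)$$
decays at the same rate.

Fix a smooth function $\rho$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The closed forms $\Phi_\pm-d(\rho(t-T+1)\alpha_\pm)$ equal $\Phi_\infty$ for $t\ge T$. By Lemma 3.8 they patch to a closed 4-form $\Psi_T$ on $M$.

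Outside the two collars $T-1\le t\le T$, the form $\Psi_T$ is a $\mathrm{Spin}(7)$-structure. On these collars it is within $O(e^{-\delta T})$ of $\Phi_\infty$ in every $C^l$ norm. There we replace it, pointwise, by the nearest $\mathrm{Spin}(7)$-form with respect to the cylindrical metric. For large $T$ this gives a smooth $\mathrm{Spin}(7)$-structure $\Phi_T$ on $M$.

The form $\phi_T=\Psi_T-\Phi_T$ satisfies $d\Phi_T+d\phi_T=0$. It is supported in the two collars, whose volume is bounded, and it is $O(e^{-\delta T})$ in $C^1$. Hence $\|\phi_T\|_{L^2}$ and $\|d\phi_T\|_{L^{10}}$ tend to zero.

On each half, the metric of $\Phi_T$ is exponentially close, with all derivatives, to a fixed ACyl metric. So its curvature is bounded and its injectivity radius is bounded below, independently of $T$. Take $\lambda=\mu=\nu=1$ in Theorem 2.3, and fix $s\le s_0$ so small that (2) and (3) hold for all large $T$. Then (1) also holds for large $T$, and the theorem applies. ∎

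## 4. Topology of the Spin(7)-manifolds

All cohomology in this section has real coefficients. Let $k\ge1$ be the number of components of $C$, and $g$ the sum of their genera, so that $\chi(C)=2(k-g)$. Following [CHNP2], let $K$ be the kernel of $H^2(V)\to H^2(S)$. Let $p$ be the dimension of the $\tau$-invariant part of $H^2(V)$.

### Cohomology of the pieces

**Lemma 4.1.**

1. *The $\iota$-invariant part of $H^2(S)$ has dimension $r=10+k-g$ and signature $(1,r-1)$. The anti-invariant part has signature $(2,20-r)$.*
2. *The surface $X$ is simply-connected, $H^3(X)=0$, and $H^2(X)\to H^2(T^3)$ is onto. The intersection form on the kernel of this map is negative definite. The $j$-invariant and anti-invariant parts of the kernel have dimensions $4+n$ and $4-n$.*
3. *The kernel of $H^3(V)\to H^3(S^1\times S)$ is $H^3(Z)$. Its $\tau$-invariant part has dimension $\frac12b^3(Z)$.*

*Proof.* (1) The Lefschetz formula gives $\chi(C)=2+r-(22-r)$. The classes of $\omega^I,\omega^J,\omega^K$ span a maximal positive subspace, and Lemma 3.3 gives the action of $\iota$ on them.

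(2) The surface $\bar X$ is simply-connected, and the section kills the meridian of $E$. So $\pi_1(X)=0$. Since $X$ has a single end, duality gives $H^3(X)=0$ and $H^3_c(X)=0$. The latter implies that the restriction map is onto. As $\chi(X)=12$ we get $b^2(X)=11$, so the kernel has dimension 8.

The kernel is the image of $H^2_c(X)$, on which the intersection form is non-degenerate. Compact cycles in $X$ are orthogonal in $\bar X$ to the isotropic class $[E]$, and $b^2_+(\bar X)=1$. So the form is negative definite.

By the Lefschetz formula, $j$ has trace $\chi(\Gamma)-1=2n-1$ on $H^2(X)$. Its trace on $H^2(T^3)$ is $-1$. So its trace on the kernel is $2n$.

(3) The first claim is the Gysin sequence $0=H^1(S)\to H^3(Z)\to H^3(V)\to H^2(S)$. Since $\tau$ reverses the orientation of $Z$, both its eigenspaces in $H^3(Z)$ are isotropic for the intersection form. So each has half the dimension. ∎

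**Lemma 4.2.** *The 4-fold $M_-$ is simply-connected. The map $H^2(M_-)\to H^2(N)$ is onto, with kernel of dimension $4+n+nk$. The space $H^3(M_-)$ has dimension $2ng$ and restricts to zero on $N$. Finally,*
$$\chi(M_-)=144+6n(k-g),\qquad \sigma(M_-)=64+2n(k-g).$$

*Proof.* The manifold $P$ is a blow-up of $X\times S$, so it is simply-connected. The quotient of a simply-connected manifold by an involution with a fixed point is simply-connected [Ar]. This is where we use $C\neq\emptyset$.

The blow-up formula gives
$$H^m(P)=H^m(X\times S)\oplus H^{m-2}(\Gamma\times C),$$
and likewise with compact supports. The classes in the second summand are invariant, and are supported near the compact exceptional divisor. The cohomology of $M_-$ is the invariant part of that of $P$.

The map $H^2(X\times S)\to H^2(T^3\times S)$ is onto, with the kernel described in Lemma 4.1(2). Also $H^3(X\times S)=0$. Since $b^0(\Gamma\times C)=nk$ and $b^1(\Gamma\times C)=2ng$, taking invariant parts proves the claims about $H^2$ and $H^3$.

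Put $e=\chi(\Gamma\times C)=4n(k-g)$. Then $\chi(P)=12\cdot24+e$, and the fixed divisor has Euler characteristic $2e$. Hence $\chi(M_-)=\frac12(288+3e)$, as claimed.

The two summands of $H^4_c(P)$ are orthogonal. The form on the second is minus the intersection form of $\Gamma\times C$, which has signature zero. In the first, $H^4_c(X)\otimes H^0(S)$ lies in the radical. What remains is the invariant part of $H^2_c(X)\otimes H^2(S)$. This is the product of the two invariant parts plus the product of the two anti-invariant parts. By Lemma 4.1,
$$\sigma(M_-)=(4+n)(r-2)+(4-n)(18-r)=64+2n(r-10). \qquad\blacksquare$$

### Cohomology of the 8-manifolds

**Theorem 4.3.** *The manifold $M=M_n(Z,\tau)$ is simply-connected, and*
$$\begin{aligned}
b^2(M)&=4+n(k+1)+p, &\qquad \chi(M)&=144+6n(k-g),\\
b^3(M)&=\tfrac12b^3(Z)+2ng+\dim K, & \sigma(M)&=64+2n(k-g).
\end{aligned}$$
*The remaining Betti number is $b^4=\chi-2-2b^2+2b^3$.*

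*Proof.* Since $V$ is simply-connected, $\pi_1(T^3\times S)\to\pi_1(T^2\times V)$ is onto. These spaces are connected double covers of $N$ and $M_+$, so $\pi_1(N)\to\pi_1(M_+)$ is onto too. As $M_-$ is simply-connected, van Kampen's theorem gives $\pi_1(M)=0$.

Consider the Mayer–Vietoris maps
$$\beta^m\colon H^m(M_+)\oplus H^m(M_-)\to H^m(N).$$
The space $H^1(N)$ is spanned by $dx$, which extends over $M_+$. So $\beta^1$ is onto, and $\beta^2$ is onto by Lemma 4.2. Hence $H^m(M)=\ker\beta^m$ for $m=2,3$.

Since $dx\wedge dy$ is anti-invariant and $H^1(V)=0$, we have $b^2(M_+)=p$. Together with Lemma 4.2 this gives $b^2(M)$.

The kernel of $\beta^3$ is the sum of $H^3(M_-)$ and the $\gamma$-invariant part of
$$\ker\big(H^3(T^2\times V)\to H^3(T^3\times S)\big)=H^3(Z)\oplus(dx\wedge K)\oplus(dy\wedge K).$$
The first summand contributes $\frac12b^3(Z)$. The second contributes the $\tau$-invariant part of $K$, and the third the anti-invariant part. This gives $b^3(M)$.

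Both $M_+$ and $N$ are covered by products with a torus, so $\chi(M)=\chi(M_-)$. The map $y\mapsto-y$ commutes with $\gamma$ and reverses the orientation of $M_+$. So $\sigma(M_+)=0$, and Novikov additivity gives $\sigma(M)=\sigma(M_-)$. ∎

**Corollary 4.4.** *The torsion-free $\mathrm{Spin}(7)$-structures of Theorem 3.9 have holonomy exactly $\mathrm{Spin}(7)$.*

*Proof.* They induce the complex orientation on $M_-$, which is the one used above. Theorem 4.3 gives $\pi_1(M)=0$ and $3\sigma-\chi=48$. So $\hat A(M)=1$, and Theorem 2.4 applies. ∎

This completes the proof of the Main Theorem.

## 5. The matching problem

For $G_2$-manifolds, both halves restrict the asymptotic K3 surface, and finding one that suits both is a central difficulty. Here the half $M_-$ exists for every real building block with $C\neq\emptyset$. What remains is to decide which real loci can be combined with a given polarisation. As in [CHNP2, §6], we do this by choosing an orthogonal triple of classes in $L_{\mathbb R}$, where $L$ is the K3 lattice.

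Call a pair of integers $(k,g)$ *admissible* if $1\le k\le10$ and $0\le g\le g_k$, where
$$(g_1,\dots,g_{10})=(10,10,7,6,6,6,3,2,2,2).$$
There are 64 admissible pairs. Put $r=10+k-g$ and $a=12-k-g$. For an even lattice with discriminant group $(\mathbb Z/2)^a$, Nikulin's invariant $\delta$ is $0$ if the discriminant quadratic form takes only integer values, and $1$ otherwise.

**Theorem 5.1** (Nikulin [Ni2, §4]). *For every admissible pair there is an involution of $L$ whose invariant lattice $L^+$ has signature $(1,r-1)$ and discriminant group $(\mathbb Z/2)^a$, with $\delta=1$ if $g\le1$. If a non-symplectic involution of a K3 surface induces this involution of $L$, then its fixed curve has $k$ components and total genus $g$.*

**Proposition 5.2.** *Let $(k,g)$ be admissible and let $d\in\{2,4\}$. Then there is a K3 surface $S$ with $\operatorname{Pic}S=\mathbb Zh$ and $h^2=d$, and an antiholomorphic involution $\iota$ of $S$ whose fixed set has $k$ components and total genus $g$.*

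*Proof.* Take the involution of Theorem 5.1. Its anti-invariant lattice $L^-$ has signature $(2,20-r)$ and the same $a$ and $\delta$ as $L^+$. Its rank is $a+2g$. Let $U$ denote the hyperbolic plane.

- If $g\ge2$, then $L^-$ has $U$ as an orthogonal summand [Ni1, Corollary 1.13.5].
- If $g=1$, then $L^-\cong U\perp\langle2\rangle\perp\langle-2\rangle^{19-r}$. This is because an indefinite even 2-elementary lattice is determined by its signature, $a$ and $\delta$ [Ni1, Theorem 3.6.2].
- If $g=0$, then $L^-\cong\langle2\rangle^2\perp\langle-2\rangle^{20-r}$. For $r<20$ the same reason applies. For $r=20$, halving the form gives a positive definite unimodular lattice of rank two.

In every case $L^-$ contains a primitive vector $h$ with $h^2=d$.

Each of the lattices $L^+$ and $L^-\cap h^\perp$ has one positive direction. Choose vectors $k_J\in L^+_{\mathbb R}$ and $k_K\in(L^-\cap h^\perp)_{\mathbb R}$ of square $d$, such that neither is orthogonal to a non-zero vector of its own lattice. This excludes only countably many hyperplanes. The vectors of $L$ orthogonal to both $k_J$ and $k_K$ are then the multiples of $h$.

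By surjectivity of the period map there is a marked K3 surface $(S,I)$ with period $k_J+ik_K$. Its Picard group is $\mathbb Zh$. After changing the sign of the marking if necessary, $h$ is ample. By Yau's theorem there is a Calabi–Yau structure with $[\omega^I]=h$, $[\omega^J]=k_J$ and $[\omega^K]=k_K$.

For the rotated surface $(S,J)$, the involution of $L$ negates the period $h-ik_K$ and fixes the Kähler class $k_J$. By the Torelli theorem it is induced by a holomorphic involution $\iota$ of $(S,J)$. This involution negates $\omega^I-i\omega^K$, and it preserves $\omega^J$ by uniqueness of the Ricci-flat metric. So $\iota$ is an isometry that reverses $I$. Theorem 5.1 describes its fixed set. ∎

Since $\iota$ has a fixed point, it lifts to an antilinear involution of the ample line bundle with class $h$. The projective model of $S$ is therefore defined over $\mathbb R$. As $\operatorname{Pic}S=\mathbb Zh$, Saint-Donat's results [SD] identify this model.

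- For $d=4$ it is a smooth real quartic $\{F_4=0\}\subset\mathbb P^3$.
- For $d=2$ it is a double plane $\{v^2=F_6\}\subset\mathbb P(1,1,1,3)$, with $F_6$ a smooth real sextic.

## 6. Examples: Spin(7)-manifolds

### Building blocks

**Example 6.1.** Each surface from Proposition 5.2 is a real anticanonical divisor in two of the following smooth real Fano 3-folds $Y$.

| $d$ | $Y$ | $S\subset Y$ | $b^3(Y)$ | $b^3(Z)$ |
|---|---|---|---|---|
| 4 | $\mathbb P^3$ | $F_4=0$ | 0 | 66 |
| 4 | $\{u^2=F_4\}\subset\mathbb P(1,1,1,1,2)$ | $u=0$ | 20 | 38 |
| 2 | $\{v^2=F_6+u^3\}\subset\mathbb P(1,1,1,2,3)$ | $u=0$ | 42 | 52 |
| 2 | $\{v^2=F_6+u^6\}\subset\mathbb P(1,1,1,1,3)$ | $u=0$ | 104 | 108 |

In each case $|-K_Y|$ is base-point free, so Proposition 3.2 gives a real building block $Z$. The Betti numbers are those of [CHNP2, Table 1]. The space $H^2(V)\cong H^2(Y)$ is spanned by an ample class, which $\tau$ negates. So $K=0$ and $p=0$.

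### Compact Spin(7)-manifolds from rank one Fano 3-folds

**Theorem 6.2.** *Let $b\in\{19,26,33,54\}$ and $n\in\{1,2,3,4\}$, and let $(k,g)$ be admissible. Then there is a closed simply-connected 8-manifold with holonomy $\mathrm{Spin}(7)$ and*
$$b^2=4+n(k+1),\qquad b^3=b+2ng,\qquad b^4=134+2b+2n(2k-g-1).$$
*These $4\cdot4\cdot64=1024$ triples are all different.*

*Proof.* For existence, apply Theorem 4.3 and Corollary 4.4 to Example 6.1, with $b=\frac12b^3(Z)$.

The Betti numbers determine $n(k+1)=b^2-4$ and $n(k-g)=(\chi-144)/6$. They therefore determine $n(g+1)$, and hence also
$$b^3-2n(g+1)=b-2n.$$
The sixteen possible values of $b-2n$ are distinct. So the Betti numbers determine $b$ and $n$, and then $k$ and $g$. ∎

The following table lists some of the manifolds obtained from $Y=\mathbb P^3$.

| $n$ | $k$ | $g$ | $b^2$ | $b^3$ | $b^4$ | $\chi$ | $\sigma$ |
|---|---|---|---|---|---|---|---|
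| 4 | 10 | 0 | 48 | 33 | 352 | 384 | 144 |
| 1 | 1 | 0 | 6 | 33 | 202 | 150 | 66 |
| 3 | 1 | 9 | 10 | 87 | 152 | 0 | 16 |
| 4 | 1 | 7 | 12 | 89 | 152 | 0 | 16 |
| 4 | 1 | 9 | 12 | 105 | 136 | −48 | 0 |
| 4 | 1 | 10 | 12 | 113 | 128 | −72 | −8 |

For the second row one can take the quartic $x_0^4=x_1^4+x_2^4+x_3^4$, whose real locus is a sphere. The last four rows, together with Hopf's theorem on vector fields, give the following.

**Corollary 6.3.** *Among closed 8-manifolds with holonomy exactly $\mathrm{Spin}(7)$ there are examples with a nowhere-vanishing vector field, with negative Euler characteristic, with zero signature and with negative signature.*

### Toric semi-Fano 3-folds

**Example 6.4.** Let $Y$ be a toric semi-Fano 3-fold with $(-K_Y)^3=2g_Y-2$, and let $\tau$ be complex conjugation. Then $|-K_Y|$ is base-point free and $\tau$ has fixed points. So Proposition 3.2 and the Main Theorem apply.

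The space $H^2(V)\cong H^2(Y)$ is spanned by toric divisors, whose classes $\tau$ negates, so $p=0$. The semi-Fano condition gives $K=0$ [CHNP2, §3], and $b^3(Z)=2g_Y$. Hence the resulting $\mathrm{Spin}(7)$-manifolds have
$$b^2=4+n(k+1),\qquad b^3=g_Y+2ng.$$
According to [CHNP2, §8] there are at least 435 459 deformation types of such $Y$. We do not claim that they all give different 8-manifolds.

## 7. Review and Outlook

The remarks in this section are informal, and nothing above depends on them.

*Parameters of the construction.* The moduli space of holonomy $\mathrm{Spin}(7)$ metrics has dimension $1+b^4_-$ [J3, §10.7]. For $Y=\mathbb P^3$, Theorem 4.3 makes this $69+n(k-1)$. If we let the lengths of the circles vary, the construction has the following parameters:

- 20 for the real quartic and its volume;
- 33 for the real pencil;
- 4 for the three circles and the neck;
- $12-n$ for $(X,j)$ and its Kähler class;
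- $nk$ for the exceptional divisors.

These also add up to $69+n(k-1)$, which suggests that the twisted connected sums fill an open subset of the moduli space.

*Further examples.* We have used only four Fano families systematically, and have distinguished the results only by their Betti numbers. The integral cohomology ring and the first Pontrjagin class should separate more of them, as they do in dimension seven. The half $M_-$ is fibred over $\mathbb C$ by products of an elliptic curve and a fixed K3 surface. Allowing the K3 surface to vary should give further halves, at the cost of a matching problem with conditions on both sides. It would be interesting to know how negative the Euler characteristic can then become.

## References

[Ar] M. A. Armstrong, *The fundamental group of the orbit space of a discontinuous group*, Proc. Cambridge Philos. Soc. 64 (1968).

[Ba] Y. Bazaikin, *A compact nonformal manifold with holonomy Spin(7)*, arXiv:2611.29751.

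[Bo] C. Borcea, *K3 surfaces with involution and mirror pairs of Calabi–Yau manifolds*, in Mirror Symmetry II, AMS/IP, 1997.

[BS] A. P. Braun and S. Schäfer-Nameki, *Spin(7)-manifolds as generalized connected sums and 3d N=1 theories*, J. High Energy Phys. (2018), arXiv:1803.10755.

[Cl] R. Clancy, *New examples of compact manifolds with holonomy Spin(7)*, Ann. Global Anal. Geom. 40 (2011).

[CHNP1] A. Corti, M. Haskins, J. Nordström and T. Pacini, *Asymptotically cylindrical Calabi–Yau 3-folds from weak Fano 3-folds*, Geom. Topol. 17 (2013).

[CHNP2] A. Corti, M. Haskins, J. Nordström and T. Pacini, *$G_2$-manifolds and associative submanifolds via semi-Fano 3-folds*, Duke Math. J. 164 (2015), arXiv:1207.4470.

[DIK] A. Degtyarev, I. Itenberg and V. Kharlamov, *Real Enriques Surfaces*, Lecture Notes in Math. 1746, Springer, 2000.

[DY] M. Doi and N. Yotsutani, *Gluing construction of compact Spin(7)-manifolds*, J. Math. Soc. Japan 71 (2019).

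[HHN] M. Haskins, H.-J. Hein and J. Nordström, *Asymptotically cylindrical Calabi–Yau manifolds*, J. Differential Geom. 101 (2015), arXiv:1212.6929.

[J1] D. Joyce, *Compact 8-manifolds with holonomy Spin(7)*, Invent. Math. 123 (1996).

[J2] D. Joyce, *A new construction of compact 8-manifolds with holonomy Spin(7)*, J. Differential Geom. 53 (1999).

[J3] D. Joyce, *Compact Manifolds with Special Holonomy*, Oxford University Press, 2000.

[Ko1] A. Kovalev, *Twisted connected sums and special Riemannian holonomy*, J. Reine Angew. Math. 565 (2003).

[Ko2] A. Kovalev, *Asymptotically cylindrical manifolds with holonomy Spin(7). I*, arXiv:1309.5027.

[KL] A. Kovalev and N.-H. Lee, *K3 surfaces with non-symplectic involution and compact irreducible $G_2$-manifolds*, Math. Proc. Cambridge Philos. Soc. 151 (2011).

[Ma] V. F. Majewski, *Spin(7)-orbifold resolutions*, arXiv:2509.16057.

[Ni1] V. V. Nikulin, *Integral symmetric bilinear forms and some of their applications*, Math. USSR Izv. 14 (1980).

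[Ni2] V. V. Nikulin, *Factor groups of groups of automorphisms of hyperbolic forms with respect to subgroups generated by 2-reflections*, J. Soviet Math. 22 (1983).

[No] J. Nordström, *Extra-twisted connected sum $G_2$-manifolds*, Ann. Global Anal. Geom. 64 (2023).

[SD] B. Saint-Donat, *Projective models of K3 surfaces*, Amer. J. Math. 96 (1974).

[Va] J. Varouchas, *Stabilité de la classe des variétés kählériennes par certains morphismes propres*, Invent. Math. 77 (1984).

[Vo] C. Voisin, *Miroirs et involutions sur les surfaces K3*, Astérisque 218 (1993).
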